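\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Note}[Thm]{Note}
\numberwithin{equation}{section}

\newcommand{\ev}{\operatorname{ev}}
\newcommand{\rem}{\operatorname{rem}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lan}{\mathfrak{L}}

\begin{document}

\title{Modular composition in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 68W30; Secondary 12Y05, 68Q25}

\begin{abstract}
The composition of two polynomials modulo a third, all of degree at most $n$,
is computed with $n\,2^{O(\sqrt{\log n})}$ ring operations. The algorithm is
deterministic, uses no divisions, and is valid over every commutative ring.
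It iterates a reduction in several variables that resembles the rational Landen
transformation.
\end{abstract}

\maketitle

\section{Introduction} \label{sec-intro}

Let $R$ be a commutative ring. Given $f, a \in R[t]$ of degree less than $n$
and a monic $h \in R[t]$ of degree $n$, the problem of {\em modular
composition} is to compute
\begin{equation}
f(a(t)) \bmod h(t).
\label{problem}
\end{equation}
It underlies the factorization of polynomials over finite fields and the
computation of minimal polynomials. In 1978 Brent and Kung \cite{bk} solved it
with $O(n^{(\omega+1)/2})$ operations, where $\omega>2$ is an admissible
exponent for matrix multiplication. Products, remainders and greatest common
divisors of polynomials have algorithms of almost linear cost. Whether the same
is true of (\ref{problem}), in terms of operations in an arbitrary field, has
remained open. See \cite{bcs,gg,ku,nssv1}.

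This paper gives an affirmative answer. We count the instructions of a
{\em straight-line program}, a fixed sequence of additions, subtractions and
multiplications that starts from the input coefficients and the constants
$0$ and $1$. We construct such a program for (\ref{problem}), the same one for
all rings $R$, of length
\begin{equation}
n \, 2^{O(\sqrt{\log n})} = n^{1+o(1)}.
\label{bound}
\end{equation}
No assumption is made on $f$, $a$ or the monic polynomial $h$. The exponent $1$
is optimal, since the output has $n$ coefficients. The precise statement,
Theorem \ref{thm-main}, allows $f$ to have several variables. It leads to almost
linear algorithms for multivariate multipoint evaluation over every field, for
the composition of multivariate power series, and for characteristic
polynomials and generic bivariate resultants in characteristic zero.

A related construction is the {\em rational Landen transformation} of Manna and
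Moll \cite{mm}. They multiply the numerator and denominator of an integrand by
a factor that makes the denominator a form in the two components of a map
conjugate to $t \mapsto t^{k}$. The terms that do not descend to the new
variable integrate to zero. What remains is an integrand of the same size, with
the same integral, so the process can be iterated. No polynomial is ever
factored. We use, under the same name, a similar descent along a power map, at constant size, with the
value of a composition as the invariant.

\medskip

Earlier work on (\ref{problem}) falls into two cases.

\medskip

\noindent
{\bf Case 1}: the ring or the modulus is special.

Umans \cite{umans} obtained $n^{1+o(1)}$ field operations in characteristic
$n^{o(1)}$, using the Frobenius map. Kedlaya and Umans \cite{ku} obtained almost
linear {\em bit} complexity over all finite fields. Their algorithm lifts the
input to $\mathbb{Z}$ and reduces it modulo small primes, so it is not
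algebraic. In the sharpened form of van der Hoeven and Lecerf \cite{hl-rev},
its overhead is $2^{O(\sqrt{\log n \log\log n})}$. The results on multivariate
multipoint evaluation have similar restrictions: they concern small
characteristic \cite{bgkm}, bit complexity over finite fields \cite{bggku}, or
numerical approximation \cite{ghhks}.

For the modulus $h = t^{n}$, Kinoshita and Li \cite{kl} found a quasi-linear
algorithm over every ring. It is based on the Graeffe iteration of Bostan and
Mori \cite{bm}, which is the Landen transformation of order $2$ written on the
circle. Their algorithm is the closest relative of the one given here.

\medskip

\noindent
{\bf Case 2}: the field and the modulus are arbitrary.

Neiger, Salvy, Schost and Villard \cite{nssv1} gave a Las Vegas algorithm with
$O(n^{1.43})$ operations. For generic inputs they later reached
$n^{(\omega+3)/4+o(1)}$ in \cite{nssv2}, the best bound known to us. It would
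still be $n^{5/4+o(1)}$ if $\omega$ could be taken equal to $2$. Almost linear
cost was known only in an {\em amortized} sense, that is, after an expensive
precomputation of algebraic relations that depend on $a$ and $h$, or on the
evaluation points \cite{nrs,hl-am}.

This is the case treated here. The bound (\ref{bound}) includes all
precomputation, and it does not use fast matrix multiplication.

\medskip

Several ingredients are borrowed. The passage from one variable of large degree
to many variables of small degree is from \cite{umans,ku}. The replacement of
high powers by precomputed relations is from \cite{nrs,hl-am}. Expansion around
a special input is Strassen's device for removing divisions \cite{strassen},
also used by Kaltofen \cite{kaltofen}. Linear systems are solved by the lifting
of Dixon \cite{dixon}, in a divide-and-conquer form as in \cite{bl}. The new
point is that, near a monomial curve, {\em the relations needed for one Landen
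transformation can be computed by the transformations already constructed}.

Section \ref{sec-example} illustrates the method. Section \ref{sec-bases}
introduces a family of bases, and Section \ref{sec-reduction} the transformation
that passes from one to the next. The relations it requires are constructed in
Section \ref{sec-relations}. The main theorem is proved in Section
\ref{sec-deformation}, and its consequences appear in Section \ref{sec-appl}.

\section{An example} \label{sec-example}

We first recall how the Landen transformation acts on a single argument $a(t)$.
For $R = \mathbb{C}$ and $N$ even, consider
\[
\frac{1}{2 \pi i} \oint \frac{P(t)}{1 - y\,a(t)} \, \frac{dt}{t^{N}},
\]
a generating function for the numbers $[t^{N-1}]\,P a^{j}$. After
multiplication of numerator and denominator by $1 - y\,a(-t)$, the denominator
is a function of $t^{2}$, and only the odd part of the numerator contributes.
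The successive denominators are the reversals in $y$ of the polynomials
\begin{equation}
H_{1}(X,y) = y - a(X), \qquad H_{2k}(X^{2},y) = H_{k}(X,y)\,H_{k}(-X,y).
\label{norm}
\end{equation}
These are defined over every ring. The polynomial $H_{k}$ is monic of degree $k$
in $y$ and satisfies $H_{k}(t^{k},a(t)) = 0$.

Let $N$ be a power of $2$. A polynomial $F(X,y)$ of degree less than $N/k$ in
$X$ and less than $k$ in $y$ has $N$ coefficients, and it represents the series
$F(t^{k},a(t))$ modulo $t^{N}$. To pass from level $2k$ to level $k$, replace
$X$ by $X^{2}$ and take the remainder modulo $H_{k}$. Neither the size nor the
series changes. Starting from $f(y)$ at level $N$, one arrives at
$f(a) \bmod t^{N}$ at level $1$. This is a form of the algorithm of \cite{kl}.

The general problem (\ref{problem}) will require several arguments
$a_{1}, \ldots, a_{m}$. To keep the size constant, the degrees in
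$y_{1}, \ldots, y_{m}$ at level $k$ should have product about $k$. The
polynomials (\ref{norm}) are then too large, since each of them has degree $k$.
Relations of the right size may not even exist. Take
\[
a_{1} = t^{2}, \qquad a_{2} = t^{3}, \qquad N = 8, \qquad k = 2.
\]
One would like to eliminate $y_{2}$ by writing
$a_{2} = c_{0}(t^{2}) + c_{1}(t^{2})\,a_{1}$, and this is impossible.

We therefore join $(a_{1},a_{2})$ to the pair $(t,t^{2})$ by
\[
u_{1} = (1-\eps)t + \eps t^{2}, \qquad u_{2} = (1-\eps)t^{2} + \eps t^{3},
\]
and look for $r(X,y_{1})$, linear in $y_{1}$, with $r(t^{2},u_{1}) = u_{2}$. At
$\eps = 0$ the solution is $X$. Its error is $\eps(t^{3}-t^{2})$. Reading
$t^{3}$ as $Xy_{1}$ and $t^{2}$ as $X$ gives the correction $\eps(Xy_{1}-X)$.
The new error is $\eps^{2}(t^{3}-t^{4})$, and so
\[
r \equiv X + \eps(Xy_{1} - X) + \eps^{2}(Xy_{1} - X^{2}) \pmod{\eps^{3}}.
\]
To find $r$ we only had to evaluate polynomials at level $2$ and read off
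coefficients.

The full series $r$ has a pole at $\eps = 1$, but this does no harm. For
instance, the transformation replaces $F = y_{1}y_{2}$ by $y_{1}r$, whose value
modulo $\eps^{3}$ is
\[
(1-\eps)^{2}t^{3} + 2\eps(1-\eps)t^{4} + \eps^{2}t^{5}.
\]
Since $F(u_{1},u_{2})$ has degree $2$ in $\eps$, this is its exact value. Now
$\eps = 1$ gives $F(a_{1},a_{2}) = t^{5}$.

The next four sections carry out this procedure in general.

\section{A family of bases} \label{sec-bases}

Logarithms are in base $2$, and all implied constants are absolute unless stated
otherwise. We use the following standard facts. Two polynomials of degree less
than $s$ can be multiplied by a straight-line program of length
\begin{equation}
\mathsf{M}(s) = O(s \log^{2}(2s))
\label{mult}
\end{equation}
over any commutative ring \cite{ck}. A bound of the same form holds for the
remainder of a polynomial of degree less than $s$ modulo a monic one
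\cite[Chapter 9]{gg}. Finally, if a product of two polynomials in several
variables has degree less than $s_{j}$ in the $j$th variable, then Kronecker
substitution computes it with $\mathsf{M}(\prod_{j} s_{j})$ operations.
Rearranging or discarding coefficients requires no instructions.

Fix an integer $m \geq 1$ and three powers of two $d \geq 2$, $N$ and $L$, with
\[
q := d^{m} \leq N.
\]
A {\em level} is a power of two $k$ with $1 \leq k \leq q$. To each level
associate the vector $e(k)$ with entries
\[
e_{i}(k) = \min \left\{ d, \, \max \{ 1, \, k/d^{\,i-1} \} \right\},
\qquad 1 \leq i \leq m.
\]
If $k = d^{\,j-1}b$ with $1 \leq b \leq d$, then
$e(k) = (d, \ldots, d, b, 1, \ldots, 1)$, with $b$ in position $j$. Thus
$\prod_{i} e_{i}(k) = k$. For $k < q$, the vector $e(2k)$ is obtained by
doubling one entry of $e(k)$. Expansion in base $d$ shows that
\begin{equation}
\alpha \mapsto \langle \alpha \rangle := \sum_{i=1}^{m} \alpha_{i}\, d^{\,i-1}
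\label{digits}
\end{equation}
is a bijection from the box $\{ 0 \leq \alpha_{i} < e_{i}(k) \}$ onto
$\{0, \ldots, k-1\}$.

For a {\em precision} $1 \leq \ell \leq L$, introduce the rings
\[
B_{\ell} = R[\eps]/(\eps^{\ell}), \qquad
A_{\ell} = B_{\ell}[t]/(t^{N}), \qquad
C_{k,\ell} = B_{\ell}[X]/(X^{N/k}),
\]
and, with $y = (y_{1}, \ldots, y_{m})$, the spaces
\begin{align*}
U_{k,\ell} & = \{ F \in C_{k,\ell}[y] \, : \,
   \deg_{y_{i}} F < e_{i}(k) \text{ for all } i \}, \\
V_{k,\ell} & = \{ F \in C_{k,\ell}[y] \, : \,
   \deg_{y_{i}} F < 2e_{i}(k) \text{ for all } i \}.
\end{align*}
Their elements have $N\ell$ and $2^{m}N\ell$ coefficients in $R$, respectively,
at every level. The product of two elements of $U_{k,\ell}$ lies in
$V_{k,\ell}$.

Now suppose that we are given $u_{1}, \ldots, u_{m} \in A_{L}$ such that
\begin{equation}
u_{i} \equiv t^{d^{\,i-1}} \pmod{\eps}.
\label{near}
\end{equation}
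Define the {\em evaluation at level $k$} by
\[
\ev_{k} : C_{k,\ell}[y] \to A_{\ell}, \qquad
F(X,y) \mapsto F(t^{k}, u_{1}, \ldots, u_{m}).
\]
It is well defined because $X^{N/k}$ is sent to $t^{N} = 0$. It is a
homomorphism of $B_{\ell}$-algebras, and it commutes with reduction to a lower
precision. We use the same symbol for an object and its reductions.

\begin{Prop}
\label{prop-basis}
The map $\ev_{k}: U_{k,\ell} \to A_{\ell}$ is bijective. For $\ell = 1$, it and
its inverse are rearrangements of coefficients.
\end{Prop}
\begin{proof}
Both sides are free $B_{\ell}$-modules of rank $N$. By (\ref{near}),
\[
\ev_{k}(X^{\beta}y^{\alpha}) \equiv t^{k \beta + \langle \alpha \rangle}
\pmod{\eps}.
\]
By (\ref{digits}), these exponents take each value $0, \ldots, N-1$ exactly
once. Hence the matrix of $\ev_{k}$ is a permutation matrix modulo $\eps$. It is
invertible because $\eps$ is nilpotent.
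\end{proof}

\section{The reduction of the polynomial} \label{sec-reduction}

For a level $k < q$, let
\[
\Gamma_{k} = \{ \gamma \in \mathbb{Z}^{m} \, : \,
0 \leq \gamma_{i} < 2e_{i}(2k)/e_{i}(k) \text{ for all } i \}.
\]
One coordinate takes four values and the others take two, so
$|\Gamma_{k}| = 2^{m+1}$.

\begin{Def}
The {\em relations of level $k$} are the polynomials
$r_{k,\gamma} \in U_{k,L}$, for $\gamma \in \Gamma_{k}$, determined by
\begin{equation}
\ev_{k}(r_{k,\gamma}) = \prod_{i=1}^{m} u_{i}^{\gamma_{i} e_{i}(k)}.
\label{relation}
\end{equation}
They exist and are unique by Proposition \ref{prop-basis}.
\end{Def}

\begin{Note}
For $m = 1$, uniqueness gives $r_{k,1} = y^{k} - H_{k}(X,y)$, where $H_{k}$ is
the polynomial (\ref{norm}) formed with $u_{1}$. Thus the relations play the
role of the transformed denominator in \cite{mm}.
\end{Note}

Let $F \in V_{2k,\ell}$. The substitution $X \mapsto X^{2}$ maps $C_{2k,\ell}$
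into $C_{k,\ell}$. Dividing the exponent of each $y_{i}$ by $e_{i}(k)$, with
remainder, gives a unique expansion
\begin{equation}
F(X^{2},y) = \sum_{\gamma \in \Gamma_{k}} F_{\gamma}(X,y)
\prod_{i=1}^{m} y_{i}^{\gamma_{i} e_{i}(k)},
\qquad F_{\gamma} \in U_{k,\ell}.
\label{split}
\end{equation}
The {\em Landen transformation of level $k$} is
\begin{equation}
\Lan_{k} : V_{2k,\ell} \to V_{k,\ell}, \qquad
\Lan_{k} F = \sum_{\gamma \in \Gamma_{k}} F_{\gamma} \, r_{k,\gamma}.
\label{landen}
\end{equation}
To state its cost, put
\[
\Lambda = \log (2^{m+2} N L).
\]

\begin{Prop}
\label{prop-step}
For every $F \in V_{2k,\ell}$,
\begin{equation}
\ev_{k}(\Lan_{k} F) = \ev_{2k}(F).
\label{invariance}
\end{equation}
Given the relations of level $k$, the polynomial $\Lan_{k}F$ is computed with
$O(4^{m} N \ell \Lambda^{2})$ operations.
\end{Prop}
\begin{proof}
Apply the homomorphism $\ev_{k}$ to (\ref{split}). The left-hand side becomes
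$\ev_{2k}(F)$. By (\ref{relation}), the right-hand side becomes
$\ev_{k}(\Lan_{k}F)$.

The $F_{\gamma}$ are obtained by rearranging coefficients. Before truncation,
the product $F_{\gamma} r_{k,\gamma}$ has degree less than $2\ell$ in $\eps$,
less than $2N/k$ in $X$, and less than $2e_{i}(k)$ in $y_{i}$. It therefore
costs
\[
\mathsf{M} \Big( 2\ell \cdot \frac{2N}{k} \cdot 2^{m} k \Big)
= \mathsf{M}(2^{m+2}N\ell) = O(2^{m} N \ell \Lambda^{2})
\]
operations. There are $2^{m+1}$ such products, and their sum takes
$O(4^{m}N\ell)$ additions.
\end{proof}

Iterating the transformation evaluates a polynomial.

\begin{Prop}
\label{prop-eval}
Let $k$ be a level, and suppose that the relations of all levels less than $k$
are given. For $F \in V_{k,\ell}$, the value $\ev_{k}(F)$ is computed with
$O(4^{m} N \ell \Lambda^{3})$ operations.
\end{Prop}
\begin{proof}
Compute
\[
G = \Lan_{1} \Lan_{2} \Lan_{4} \cdots \Lan_{k/2} F \in V_{1,\ell},
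\]
with $G = F$ if $k = 1$. This takes $\log k \leq \Lambda$ transformations, and
$\ev_{k}(F) = \ev_{1}(G)$ by (\ref{invariance}). The ring $C_{1,\ell}$ is
$A_{\ell}$, with $X = t$, and $G$ has degree at most one in each $y_{i}$.
Substituting $u_{1}, \ldots, u_{m}$ in turn takes $2^{m}-1$ products and sums
in $A_{\ell}$, each of cost $O(N \ell \Lambda^{2})$.
\end{proof}

\section{The construction of the relations} \label{sec-relations}

The relations of level $k$ are found by inverting $\ev_{k}$. Proposition
\ref{prop-eval} evaluates at level $k$ {\em without using the relations of level
$k$}, and the inverse modulo $\eps$ is free. These two facts are enough.

\begin{Prop}
\label{prop-interp}
Let $k$ be a level, and suppose that the relations of all levels less than $k$
are given. Let $\ell \leq L$ be a power of two and $w \in A_{\ell}$. Then the
polynomial $F \in U_{k,\ell}$ with $\ev_{k}(F) = w$ is computed with
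$O(4^{m} N \ell \Lambda^{4})$ operations.
\end{Prop}
\begin{proof}
For $\ell = 1$, use Proposition \ref{prop-basis}. For $\ell = 2j$, proceed as
follows.
\begin{enumerate}
\item Find recursively $F_{0} \in U_{k,j}$ with
$\ev_{k}(F_{0}) \equiv w \pmod{\eps^{j}}$.
\item Regard $F_{0}$ as an element of $U_{k,\ell}$, by appending zero
coefficients, and compute $w - \ev_{k}(F_{0}) \in A_{\ell}$ by Proposition
\ref{prop-eval}. This has the form $\eps^{j}w_{1}$, and $w_{1} \in A_{j}$ is
read off from its coefficients.
\item Find recursively $F_{1} \in U_{k,j}$ with $\ev_{k}(F_{1}) = w_{1}$, and
return $F_{0} + \eps^{j}F_{1}$.
\end{enumerate}
The map $\ev_{k}$ is $B_{\ell}$-linear, and multiplication by $\eps^{j}$ in
$A_{\ell}$ depends only on classes modulo $\eps^{j}$. Hence
\[
\ev_{k}(F_{0} + \eps^{j}F_{1}) = \ev_{k}(F_{0}) + \eps^{j}w_{1} = w.
\]
The number $T(\ell)$ of operations satisfies $T(1) = 0$ and
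\[
T(\ell) \leq 2\,T(\ell/2) + O(4^{m} N \ell \Lambda^{3}).
\]
The recursion has depth $\log \ell \leq \Lambda$, which gives the bound.
\end{proof}

\begin{Thm}
\label{thm-near}
Given $u_{1}, \ldots, u_{m} \in A_{L}$ satisfying (\ref{near}) and
$F \in U_{q,L}$, the value $\ev_{q}(F)$ is computed with
$O(8^{m} N L \Lambda^{5})$ operations.
\end{Thm}
\begin{proof}
Construct and store the relations of levels $k = 1, 2, 4, \ldots, q/2$, in this
order. The exponents in (\ref{relation}) are less than $4d$. By repeated
squaring, each right-hand side takes $O(m \log (4d)) = O(\Lambda)$ products in
$A_{L}$, and so $O(NL\Lambda^{3})$ operations. The relation $r_{k,\gamma}$ is
then obtained from Proposition \ref{prop-interp}, which uses only relations
already stored.

There are $2^{m+1} \log q \leq 2^{m+1}\Lambda$ relations in all, and each costs
$O(4^{m}NL\Lambda^{4})$ operations. One more application of Proposition
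\ref{prop-eval}, at level $q$, gives $\ev_{q}(F)$.
\end{proof}

\section{The deformation of the arguments} \label{sec-deformation}

We now remove the assumption (\ref{near}).

\begin{Thm}
\label{thm-series}
Let $m \geq 1$, and let $d \geq 2$ and $N \geq d^{m}$ be powers of two. Let
$F \in R[y_{1}, \ldots, y_{m}]$ have degree less than $d$ in each variable, and
let $a_{1}, \ldots, a_{m} \in R[t]/(t^{N})$ be arbitrary. Then
$F(a_{1}, \ldots, a_{m})$ is computed by a straight-line program of length
\begin{equation}
O(8^{m} \, m d \, N \log^{5} N).
\label{cost}
\end{equation}
\end{Thm}
\begin{proof}
Let $L$ be the least power of two with $L \geq md$, and define
\[
u_{i} = t^{d^{\,i-1}} + \eps \big( a_{i} - t^{d^{\,i-1}} \big).
\]
These satisfy (\ref{near}). Since $e(q) = (d, \ldots, d)$, the polynomial $F$ is
an element of $U_{q,L}$ that involves neither $X$ nor $\eps$. Theorem
\ref{thm-near} gives $F(u_{1}, \ldots, u_{m})$ modulo $\eps^{L}$.

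Each $u_{i}$ has degree at most one in $\eps$, and the total degree of $F$ is at
most $m(d-1) < L$. Therefore $F(u_{1}, \ldots, u_{m})$, as a polynomial in
$\eps$ over $R[t]/(t^{N})$, has degree less than $L$, and it has been computed
exactly. Its value at $\eps = 1$ is $F(a_{1}, \ldots, a_{m})$, and this takes
fewer than $NL$ further additions.

Finally, $2^{m} \leq N$ and $md \leq d^{m} \leq N$, so $L \leq N$ and
$\Lambda = O(\log N)$. Together with $L < 2md$, this gives (\ref{cost}).
\end{proof}

\begin{Cor}
\label{cor-exact}
Let $F$ be as above, and let $b_{1}, \ldots, b_{m} \in R[x_{1}, \ldots, x_{w}]$
have degree less than $n$ in each variable. Then the polynomial
$F(b_{1}, \ldots, b_{m})$ is computed exactly within the bound (\ref{cost}),
where $N$ is the least power of two with
\[
N \geq \max \{ d^{m}, \, (mdn)^{w} \}.
\]
\end{Cor}
\begin{proof}
The result has degree less than $mdn$ in each variable. Its coefficients can
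therefore be read off from its image under $x_{j} \mapsto t^{(mdn)^{j-1}}$,
which has degree less than $N$. Apply Theorem \ref{thm-series} to the images of
the $b_{i}$.
\end{proof}

It remains to choose $m$ and $d$. The factor $8^{m}$ is small when $m$ is small,
and the factor $d$ is small when $m$ is large.

\begin{Thm}
\label{thm-main}
Let $n, v \geq 1$ and $D \geq 2$, and put $S = \max \{ n, D^{v} \}$. There is a
straight-line program of length
\[
S \, 2^{O(v + \sqrt{\log S})}
\]
with the following property. For every commutative ring $R$, given a monic
$h \in R[t]$ of degree $n$, polynomials $a_{1}, \ldots, a_{v} \in R[t]$ of
degree less than $n$, and $f \in R[z_{1}, \ldots, z_{v}]$ of degree less than
$D$ in each variable, it computes
\[
f(a_{1}, \ldots, a_{v}) \bmod h.
\]
In particular, (\ref{problem}) is computed with $n \, 2^{O(\sqrt{\log n})}$
operations.
\end{Thm}
\begin{proof}
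Choose
\begin{equation}
s = \Big\lceil \sqrt{(\log D)/v} \, \Big\rceil, \qquad
\delta = \lceil (\log D)/s \rceil, \qquad d = 2^{\delta}, \qquad m = vs.
\label{choice}
\end{equation}
Then $D \leq d^{s} \leq 2^{s}D$. Since $v \log D \leq \log S$, it follows that
\begin{equation}
m \leq v + \sqrt{\log S}, \qquad \delta \leq 1 + \sqrt{\log S}, \qquad
d^{m} \leq 2^{m} S.
\label{sizes}
\end{equation}

Write the exponents of $f$ in base $d$. This rearranges $f$ into a polynomial
$F$ in $m$ variables $y_{j,i}$, for $1 \leq j \leq v$ and $0 \leq i < s$. It
has degree less than $d$ in each of them, and it returns $f$ under the
substitution $y_{j,i} = z_{j}^{d^{i}}$. Compute
\[
b_{j,i} = a_{j}^{d^{i}} \bmod h
\]
with at most $m\delta$ squarings modulo $h$. Then
\[
F(b) \equiv f(a_{1}, \ldots, a_{v}) \pmod{h}.
\]
Compute the polynomial $F(b)$ by Corollary \ref{cor-exact} with $w = 1$, and
take its remainder modulo $h$.

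By (\ref{sizes}), the parameter of that corollary satisfies
$N \leq 2^{m+1} m d \, S$. The total cost is
\[
O \big( 8^{m} m d \, N \log^{5} N \big)
= O \big( 16^{m} (md)^{2} \, S \log^{5} N \big)
= S \, 2^{O(v + \sqrt{\log S})}.
\]
All the steps are fixed sequences of ring operations, determined by $n$, $v$
and $D$ alone.
\end{proof}

\section{Some consequences} \label{sec-appl}

This section applies the previous results to four related problems. The
reductions follow known lines. In Corollaries \ref{cor-mme}, \ref{cor-char} and
\ref{cor-res} the algorithms may also use constants and divisions in the base
field.

\begin{Cor}
\label{cor-mme}
Let $K$ be any field. A polynomial over $K$ in $v$ variables, of degree less
than $D \geq 2$ in each, can be evaluated at $n$ arbitrary points of $K^{v}$
with $S \, 2^{O(v + \sqrt{\log S})}$ operations in $K$, where
$S = \max\{n, D^{v}\}$. This is $S^{1+o(1)}$ as $D \to \infty$, uniformly in
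$v$.
\end{Cor}
\begin{proof}
Suppose first that $K$ contains distinct elements $\tau_{1}, \ldots, \tau_{n}$.
Let $h = \prod_{j} (t - \tau_{j})$, and interpolate $a_{1}, \ldots, a_{v}$ so
that $(a_{1}(\tau_{j}), \ldots, a_{v}(\tau_{j}))$ is the $j$th point. Apply
Theorem \ref{thm-main} and evaluate the result at the $\tau_{j}$. The univariate
steps cost $O(v \, \mathsf{M}(n) \log (2n))$ operations \cite[Chapter 10]{gg}.
If $K$ has fewer than $n$ elements, work in a fixed extension of degree
$\lceil \log n \rceil$, at an extra factor $O(\log^{2} n)$. The last assertion
follows from $v \leq \log S/\log D$.
\end{proof}

\begin{Cor}
\label{cor-multi}
Fix $v$. Let $f, g_{1}, \ldots, g_{v}$ be power series in $v$ variables over a
commutative ring, where the $g_{j}$ have no constant term. The terms of total
degree less than $n$ in $f(g_{1}, \ldots, g_{v})$ are computed with
$n^{v} \, 2^{O(\sqrt{\log n})}$ operations. The implied constant depends on $v$.
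\end{Cor}
\begin{proof}
Truncate all the series to total degree less than $n$. Choose $d$ and $m$ by
(\ref{choice}) with $D = n$, form $F$ as in the proof of Theorem
\ref{thm-main}, and let $b_{j,i}$ be the truncation of $g_{j}^{d^{i}}$. Apply
Corollary \ref{cor-exact} with $w = v$ and truncate the result. Here
$N \leq 2^{m+1}(mdn)^{v}$, and $m$ and $\log d$ are $O(\sqrt{\log n})$.
\end{proof}

For the next two results we use the theorem of Baur and Strassen \cite{bs}: if a
straight-line program of length $T$ computes a polynomial, then one of length
$O(T)$ computes all its first partial derivatives. We also use the fact that a
monic polynomial of degree $n$ is recovered from the first $n$ power sums of its
roots with $O(\mathsf{M}(n))$ operations, provided $1, \ldots, n$ are
invertible. This is the exponential of a power series \cite{bk}.

\begin{Cor}
\label{cor-char}
Let $h \in R[t]$ be monic of degree $n$, let $a \in R[t]/(h)$, and let $\lambda$
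be a linear form on $R[t]/(h)$, given by its values on $1, t, \ldots, t^{n-1}$.
The elements $\lambda(a^{j})$, for $0 \leq j \leq n$, are computed with
$n \, 2^{O(\sqrt{\log n})}$ operations. If $R$ is a field of characteristic zero
or greater than $n$, the same bound holds for the characteristic polynomial of
$a$.
\end{Cor}
\begin{proof}
Theorem \ref{thm-main} gives a program for $\lambda(f(a))$, where
$f = \sum_{j \leq n} f_{j}z^{j}$. Its derivative with respect to $f_{j}$ is
$\lambda(a^{j})$. For the second assertion, let $\lambda$ be the trace. The
values $\Tr(t^{i})$ are the coefficients of the expansion of $h'/h$ at infinity,
and the values $\Tr(a^{j})$ are the required power sums.
\end{proof}

Van der Hoeven and Lecerf \cite{hl-res} used the algorithm of \cite{ku} to
compute generic bivariate resultants over finite fields. The same plan now works
in characteristic zero.

\begin{Cor}
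\label{cor-res}
Let $K$ be a field of characteristic zero. Let $P, Q \in K[x,y]$ have total
degree $n$, and assume that their homogeneous parts of degree $n$ are coprime.
Then $\Res_{y}(P,Q)$, normalized to be monic, is computed with
$n^{2} \, 2^{O(\sqrt{\log n})}$ operations in $K$.
\end{Cor}
\begin{proof}
The algebra $K[x,y]/(P,Q)$ has dimension $n^{2}$, and the monic resultant is the
characteristic polynomial of $x$ in it. As in Corollary \ref{cor-char}, it is
enough to give a program for $f \mapsto \Tr f(x)$, where $\deg f \leq n^{2}$.

Put $E = 2n-1$. The Euclidean algorithm, applied to the parts of degree $n$,
produces in $O(n^{2})$ operations forms $\alpha_{i}, \beta_{i}$ of degree $n-1$
such that
\[
g_{1} := \alpha_{1}P + \beta_{1}Q = x^{E} + \rho_{1}, \qquad
g_{2} := \alpha_{2}P + \beta_{2}Q = y^{E} + \rho_{2},
\]
with $\deg \rho_{i} < E$. Every polynomial $G$ has a unique remainder $\rem G$
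modulo $(g_{1},g_{2})$ of degree less than $E$ in each variable. We use three
classical properties of the global residue, for which see \cite{cds}.
\begin{itemize}
\item $\Tr G$ is the residue of $GJ$ with respect to $(P,Q)$, where $J$ is the
Jacobian determinant of $(P,Q)$.
\item The residue of $G$ with respect to $(P,Q)$ equals the residue of
$G \cdot (\alpha_{1}\beta_{2} - \alpha_{2}\beta_{1})$ with respect to
$(g_{1},g_{2})$.
\item The residue of $G$ with respect to $(g_{1},g_{2})$ is the coefficient of
$(xy)^{E-1}$ in $\rem G$.
\end{itemize}
Together they give
\begin{equation}
\Tr G = [(xy)^{E-1}] \,
\rem \big( G J (\alpha_{1}\beta_{2} - \alpha_{2}\beta_{1}) \big).
\label{trace}
\end{equation}

The remainder of a polynomial of total degree at most $\Delta \geq E$, with the
quotients $q_{1}$ and $q_{2}$, takes $O(\mathsf{M}(\Delta^{2}) \log (2\Delta))$
operations. This is a case of the fast division in \cite{hoeven}, and the
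argument is short. Treat a range of $j$ consecutive degrees recursively. If
$j = 1$, sort the monomials into those divisible by $x^{E}$, the others
divisible by $y^{E}$, and the rest. If $j > 1$, treat the upper half of the
range, subtract from the lower half the resulting terms of
$q_{1}\rho_{1} + q_{2}\rho_{2}$ that fall in it, and treat the lower half. Only
the top $j$ homogeneous components of the $\rho_{i}$ enter the subtraction, so
it costs $O(\mathsf{M}(j\Delta))$. Summing over the recursion gives the claim.

Now choose $d$ and $m$ by (\ref{choice}) with $v = 1$ and $D = n^{2}+1$, and
form $F$ from $f$. Compute $b_{i} = \rem (x^{d^{i}})$ by repeated squaring, and
$G = F(b)$ by Corollary \ref{cor-exact} with $w = 2$. Then
$G \equiv f(x) \pmod{(P,Q)}$, and $G$ has total degree $O(mdn)$. Formula
(\ref{trace}) gives $\Tr f(x)$. Every step costs
$n^{2} \, 2^{O(\sqrt{\log n})}$ operations.
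\end{proof}

\section{Conclusions} \label{sec-conclusions}

Modular composition has almost linear algebraic complexity over every
commutative ring. The factor $2^{O(\sqrt{\log n})}$ comes from balancing the
number of variables against their degree, and we do not know whether it can be
replaced by a power of $\log n$. The result is asymptotic, and no claim is made
about practical running times.

\end{document}
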